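\documentclass[11pt]{amsart}
\usepackage[margin=2.65cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\weakly}{\rightharpoonup}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title[Global attraction for atoms and molecules]{Global attraction and ionisation bounds for the Schr\"odinger-Poisson dynamics of atoms and molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the time-dependent Schr\"odinger-Poisson system, written as the Hartree equation
\[
i\partial_t u=-\Delta u-V(x)u+\Big(\frac1{|x|}\star|u|^2\Big)u,\qquad x\in\R^3,
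\]
where $V$ is the Coulomb potential of fixed nuclei of total charge $Z$. We show that, for data in $H^1(\R^3)$ of any size and without symmetry, all weak limits as $t\to\infty$ lie in a bounded set which depends only on $V$. For an atom, the charge in any fixed ball is asymptotically at most $2Z$. This proves a conjecture of Lenzmann and Lewin up to the value of the constant. The bound was known only for long time averages, and with $4Z$ for nonradial data. Our estimates also show that the many-body Hamiltonian of a molecule has no eigenvalue, embedded or not, when the number of electrons is large. The proofs combine inequalities of Coulomb-Sobolev and Pohozaev type with a virial functional whose radius moves with the solution.
\end{abstract}
\maketitle

\section{Introduction}

\noindent We consider the evolution equation
\begin{equation}\label{H}\tag{$\mathcal H$}
i\partial_t u=-\Delta u-V(x)u+\phi_u u,\qquad \phi_u=\frac1{|x|}\star|u|^2,\qquad (t,x)\in\R\times\R^3,
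\end{equation}
where
\[
V(x)=\sum_{k=1}^K\frac{Z_k}{|x-a_k|},\qquad Z_k>0,\qquad Z=\sum_{k=1}^KZ_k,\qquad d=\max_k|a_k|.
\]
It is the mean field model for a cloud of charge $|u|^2$ around nuclei placed at the points $a_k$. We distinguish two cases:
\begin{enumerate}[label=$\mathbf{(V_{\arabic*})}$]
\item\label{atom} the \emph{atomic case}, in which $K=1$ and $a_1=0$;
\item\label{mol} the \emph{molecular case}, in which $K$ and the points $a_k$ are arbitrary.
\end{enumerate}
The potential $\phi_u$ is the solution in $D^{1,2}(\R^3)$ of
\begin{equation}\label{poisson}
-\Delta\phi_u=4\pi|u|^2 .
\end{equation}
We set
\[
M(u)=\int|u|^2,\qquad T(u)=\int|\nabla u|^2,\qquad D(u)=\int\phi_u|u|^2=\frac1{4\pi}\int|\nabla\phi_u|^2,
\]
where integrals without a domain are over $\R^3$. By a \emph{solution} we mean a solution of \eqref{H} in $C(\R;H^1(\R^3))$. Solutions conserve the charge $M$ and the energy
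\[
\E(u)=T(u)-\int V|u|^2+\frac12D(u),
\]
and are bounded in $H^1$. What stays near the nuclei for large times is described by the set
\[
\Omega(u)=\{v\in H^1:\ u(t_n)\weakly v\text{ in }H^1\text{ for some }t_n\to+\infty\}.
\]
The conservation laws bound $\Omega(u)$ in terms of $u(0)$. Our question is whether $\Omega(u)$ is bounded \emph{independently of the solution}, that is, whether the nuclei eventually expel all but a fixed amount of charge and energy.

The stationary theory is classical. Lieb \cite{Lieb} proved that a ground state of the many-body problem has fewer than $2Z+K$ electrons, and his argument bounds the charge of the standing waves of \eqref{H} by $2Z$. For an atom the largest charge of a Hartree minimiser is $\gamma_cZ$, where $\gamma_c>1$ by Benguria and Lieb \cite{BL}. Numerically $\gamma_c\approx1.21$ \cite{Baum}, and Benguria and Tubino \cite{BT} proved that $\gamma_c\le1.5211$.

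The dynamical question was raised by Lenzmann and Lewin \cite{LL}, whose paper is the closest to ours. They conjectured that, for an atom, every element of $\Omega(u)$ is a stationary state. As a weaker statement they conjectured that the local charge and kinetic energy are asymptotically bounded by the largest values they take on stationary states. They proved that
\begin{equation}\label{LLbound}
\limsup_{\tau\to\infty}\frac1\tau\int_0^\tau\!\!\int_{B_r}|u(t,x)|^2\dif x\dif t\le 4Z\qquad\text{for all }r>0,
\end{equation}
with $2Z$ for radial solutions, together with a bound of order $Z^3$ for the averaged local kinetic energy. Estimate \eqref{LLbound} allows an arbitrarily large charge to return to the nucleus along a sparse sequence of times, so it does not bound $\Omega(u)$. For more than one nucleus we know of no such bound, even on average. A global attractor was constructed by Tao \cite{Tao} for radial solutions of a local defocusing equation with a compactly supported potential, in dimension at least $11$. Recent work on modified scattering for Hartree equations, such as \cite{PX,Xie}, concerns solutions which disperse.

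Two of our estimates are related to the work of Dutko, Mercuri and Tyler \cite{DMT} on stationary Schr\"odinger-Poisson systems. They extract a priori bounds from the Coulomb repulsion by testing the Poisson equation in two ways. Testing with $|u|$, after P.-L. Lions \cite{Lions}, gives a Coulomb-Sobolev inequality which controls local terms without using the $L^2$ norm \cite[Lemma 2.3]{DMT}. Testing with $x\cdot\nabla\phi_u$ leads to a Pohozaev-type inequality, under a one-sided condition on a weight \cite[Lemma 2.4]{DMT}. Both devices have counterparts here. The first makes our energy bounds independent of the initial charge. The second removes the factor $2$ between the radial and nonradial cases.

\subsection{Main Results}
In the atomic case we prove the following.

\begin{theorem}[\textbf{Global attraction under \ref{atom}}]\label{thmA}
Assume \ref{atom} and let $u$ be any solution. Then every $v\in\Omega(u)$ satisfies
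\[
M(v)\le 2Z,\qquad \E(v)\le0,\qquad T(v)\le Z^3 .
\]
Moreover, for all $r>0$ and $\tau>0$,
\begin{equation}\label{local}
\limsup_{t\to+\infty}\int_{B_r}|u(t,x)|^2\dif x\le 2Z,\qquad
\limsup_{t\to+\infty}\frac1\tau\int_t^{t+\tau}\!\!\int_{B_r}|\nabla u|^2\le Z^3 .
\end{equation}
\end{theorem}

Thus Lieb's constant holds at all large times and without symmetry. The proof has two main steps. First, the elements of $\Omega(u)$ do not radiate: their radial momentum beyond distance $R$ is $O(R^{-1/2})$. Second, if the charge of a solution exceeds $2Z$, then its radial momentum is strictly increasing, provided that $R=R(t)$ is chosen so as to keep a suitably weighted exterior charge constant. These two facts are incompatible.

The weight $s-\arctan s$ and the treatment of the kinetic term come from \cite{LL}. Convex weights depending on time go back to Graf \cite{Graf} and Derezi\'nski \cite{Der}.

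For molecules the virial identities contain the forces exerted on the nuclei, which scale like the kinetic energy. We show that on average they are of lower order with respect to $T+D$.

\begin{theorem}[\textbf{Global attraction under \ref{mol}}]\label{thmB}
There is an absolute constant $C_0$ such that, under \ref{mol}, for any solution $u$ and every $v\in\Omega(u)$,
\[
M(v)\le 2Z+C_0Z^2d\,(1+Zd)^3,\qquad T(v)+D(v)\le C_0Z^3(1+Zd)^6 .
\]
In particular $\limsup_{t\to+\infty}\int_{B_r}|u(t,x)|^2\dif x\le2Z+C_0Z^2d(1+Zd)^3$ for all $r>0$.
\end{theorem}

The same estimates apply to the linear many-body operator
\[
H_N=\sum_{i=1}^N\big(-\Delta_i-V(x_i)\big)+\sum_{i<j}\frac1{|x_i-x_j|}\qquad\text{on }L^2(\R^{3N}).
\]
Lieb's theorem does not exclude eigenvalues embedded in the essential spectrum. For atoms these were excluded in \cite{LL} when $N\ge4Z+1$. We treat an arbitrary molecule.

\begin{theorem}[\textbf{Absence of eigenvalues under \ref{mol}}]\label{thmC}
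If $N>4Z(1+Zd)^6+1$, then $H_N$ has no eigenvalue. In particular it has none on the fermionic or bosonic subspaces, with or without spin.
\end{theorem}

\begin{remark}
Theorems \ref{thmA} and \ref{thmB} settle the existence of a bounded attracting set for the weak topology. They do not prove the conjectures of \cite{LL} in their sharp form. We do not show that the limits are stationary, the constant $2$ is not expected to be optimal, and the second estimate in \eqref{local} involves a time window, although an arbitrarily short one. Unlike Lieb's bound, our molecular bounds depend on $d$.
\end{remark}

\subsection{Outline}
Section \ref{sec:prelim} collects the estimates valid for all solutions: a Coulomb-Sobolev type inequality, the virial inequalities, and a bound on the propagation of energy. Section \ref{sec:limit} studies the solutions issued from $\Omega(u)$. Theorem \ref{thmA} is proved in Section \ref{sec:atom}, and Theorems \ref{thmB} and \ref{thmC} in Section \ref{sec:mol}. The Appendix contains the proof of the Pohozaev-type inequality.

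\section{Preliminaries}\label{sec:prelim}

\noindent We write $\rho=|u|^2$, $j=\im(\bar u\nabla u)$, $r=|x|$ and $j_r=j\cdot x/r$. For solutions, $\partial_t\rho+2\diver j=0$. Unless otherwise stated, $C$ denotes constants which depend only on $V$ and on a bound for $\sup_t\|u(t)\|_{H^1}$. We fix a radial $\chi_0\in C_c^\infty(B_2)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $B_1$.

\subsection{Functional setting}
The Hardy and Coulomb uncertainty inequalities read
\begin{equation}\label{hardy}
\int\frac{\rho}{|x-a|^2}\le4T(u),\qquad \int\frac{\rho}{|x-a|}\le\big(M(u)T(u)\big)^{1/2},\qquad a\in\R^3 .
\end{equation}
They bound $\ph\phi_u$ in $W^{1,\infty}$, and they bound solutions in $H^1$. For every datum in $H^1$ there is a unique solution. It depends continuously on the datum, locally uniformly in time, and it belongs to $C(\R;H^2)\cap C^1(\R;L^2)$ if the datum is in $H^2$; see \cite{CG,Caz}.

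\begin{lemma}[\textbf{Invariance of $\Omega(u)$}]\label{invariance}
Let $t_n\to+\infty$ and $u(t_n)\weakly v$, and let $U$ be the solution with $U(0)=v$. Then $u(t_n+t)\weakly U(t)$ in $H^1$ for all $t\in\R$. In particular $U(t)\in\Omega(u)$.
\end{lemma}
\begin{proof}
The functions $u_n=u(t_n+\cdot)$ are bounded in $L^\infty(\R;H^1)$, and $\partial_tu_n$ is bounded in $L^\infty(\R;H^{-1})$. Along a subsequence, $u_n(t)\weakly\tilde U(t)$ for every $t$, and $|u_n(t)|^2\to|\tilde U(t)|^2$ in $L^2_{\rm loc}$. Since the charge is bounded and $1/|x|$ vanishes at infinity, $\phi_{u_n(t)}\to\phi_{\tilde U(t)}$ pointwise and boundedly. Hence $\tilde U$ solves \eqref{H} with datum $v$. By \eqref{hardy},
\[
\|\phi_U-\phi_{\tilde U}\|_\infty\le C\|U-\tilde U\|_2,
\]
so Duhamel's formula and Gronwall's lemma give $\tilde U=U$.
\end{proof}

The next estimate is an endpoint companion of the inequality $\int|u|^3\lesssim(T(u)D(u))^{1/2}$ used in \cite{DMT}, and has the same scaling. For related estimates in Thomas-Fermi-von Weizs\"acker theory see \cite{BBL}.

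\begin{lemma}[\textbf{Coulomb-Sobolev type inequality}]\label{CS}
For all $u\in H^1$ and $\mu>0$,
\[
\|\phi_u\|_\infty\le\Big(\frac{\mu D(u)}2\Big)^{1/2}+\frac{T(u)}\mu .
\]
In particular $\|\phi_u\|_\infty\le2\big(T(u)+D(u)\big)^{2/3}$.
\end{lemma}
\begin{proof}
By translation it suffices to estimate $\phi_u(0)$. Let $h=(1-e^{-\mu r})/r$. Then
\[
0<h\le\mu,\qquad -\Delta h=\mu^2\frac{e^{-\mu r}}r,\qquad \int|\nabla h|^2=2\pi\mu .
\]
Testing \eqref{poisson} with $h$ and using the Cauchy-Schwarz inequality, we get $\int h\rho\le(\mu D/2)^{1/2}$. Also $-\Delta h\ge\mu\,r^{-1}e^{-\mu r}h$, and testing this with $\rho/h$ gives $\mu\int r^{-1}e^{-\mu r}\rho\le T$. Adding the two estimates proves the first claim. For the second take $\mu=(T+D)^{1/3}$.
\end{proof}

\subsection{Virial inequalities}
We call $f\in C^2(\R^3)$ a \emph{weight} if $\nabla f$, $D^2f$ and $\nabla\Delta f$ are bounded, and the distribution $\Delta^2f$ is a function with $|\Delta^2f|\le C(1+r^{-1})$. For every weight and every solution we have the virial identity
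\begin{equation}\label{virial}
\ddt\int\nabla f\cdot j=\mathcal K_f(u)+\int\rho\,\nabla f\cdot\nabla V+\mathcal C_f(u),
\end{equation}
where
\begin{gather*}
\mathcal K_f(u)=2\int D^2f(\nabla\bar u,\nabla u)-\frac12\int\rho\,\Delta^2f,\\
\mathcal C_f(u)=-\int\rho\,\nabla f\cdot\nabla\phi_u=\frac12\iint\frac{(\nabla f(x)-\nabla f(x'))\cdot(x-x')}{|x-x'|^3}\rho(x)\rho(x').
\end{gather*}
For data in $H^2$ this is the usual computation. It extends to $H^1$ because every term is continuous on $H^1$, by \eqref{hardy}. If $f$ is convex, the kernel of $\mathcal C_f$ is nonnegative. If $f$ is radial and $\nabla f=y(r)x/r$, then $D^2f$ has the radial eigenvalue $y'$ and the double tangential eigenvalue $y/r$, and $\Delta^2f=y'''+4y''/r$.

For $R>0$ we write $s=r/R$ and use the convex weight $f_R=R(s-\arctan s)$. We put
\[
\xi(s)=\frac{s^2}{1+s^2},\qquad g(s)=\arctan s-\frac s{1+s^2},
\]
so that $\nabla f_R=\xi(s)x/r$ and $g'=s\xi'$. The function $g$ increases from $0$ to $\pi/2$. We define
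\[
P_R(u)=\int\xi(s)j_r,\qquad G_R(u)=\int g(s)\rho,\qquad M_R(u)=\int\frac\rho{1+s^2}.
\]
These are smoothed versions of the radial momentum outside $B_R$, the charge outside $B_R$, and the charge inside $B_R$. The following lemma is proved in the Appendix.

\begin{lemma}[\textbf{Pohozaev-type inequality}]\label{poh}
For all $u\in H^1$ and $R>0$ we have $\mathcal C_{f_R}(u)\ge M_R(u)^2/(2R^2)$.
\end{lemma}

\begin{lemma}[\textbf{Kinetic and nuclear terms}]\label{static}
For $u\in H^1$ and $R>0$ let $\gamma=\int_{\{u\ne0\}}\xi'(s)j_r^2/\rho$. Then
\[
\mathcal K_{f_R}(u)\ge\frac{2\gamma}R-\frac{3M_R}{2R^3},\qquad
\int\rho\,|\nabla f_R|\,|\nabla V|\le\frac Z{R^2}\big(M_R^{1/2}+2d\,T^{1/2}\big)^2 .
\]
\end{lemma}
\begin{proof}
Let $y(r)=\xi(r/R)$ and $\psi=|u|$. Dropping the tangential derivatives,
\[
D^2f_R(\nabla\bar u,\nabla u)\ge y'\Big((\partial_r\psi)^2+\frac{j_r^2}\rho\Big)\quad\text{a.e. on }\{u\neq0\}.
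\]
Since $r^2(\partial_r\psi)^2=(\partial_r(r\psi))^2-\partial_r(r\psi^2)$, an integration by parts along rays gives $\int y'(\partial_r\psi)^2\ge\int\rho\,y''/r$. This cancels the term $4y''/r$ in $\Delta^2f_R$, and so
\[
\mathcal K_{f_R}\ge\frac{2\gamma}R-\frac12\int y'''\rho .
\]
The first estimate follows from $\xi'''=24s(s^2-1)(1+s^2)^{-4}\le3(1+s^2)^{-1}$. For the second, note that
\[
\frac{|\nabla f_R|}{|x-a_k|^2}\le\frac1{R^2(1+s^2)}\Big(1+\frac d{|x-a_k|}\Big)^2,
\]
and use Minkowski's inequality and \eqref{hardy}.
\end{proof}

We now let the radius depend on time.

\begin{lemma}[\textbf{Virial inequality with a moving radius}]\label{moving}
Let $u$ be a solution and $R(t)>0$ a $C^1$ function. Then $P(t)=P_{R(t)}(u(t))$ and $G(t)=G_{R(t)}(u(t))$ satisfy
\begin{equation}\label{main}
\dot P-\frac12\dot R\,\dot G\ge\frac1{R^2}\Big(\frac{M_R^2}2-Z\big(M_R^{1/2}+2d\,T^{1/2}\big)^2-\frac{3M_R}{2R}\Big).
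\end{equation}
Consequently, if $R_1,R_2\ge1$, $c_1,c_2>0$ and $t_2-t_1\ge|R_1-R_2|/\min(c_1,c_2)$, then
\begin{equation}\label{tent}
P_{R_1}(u(t_1))-\frac{c_1}2G_{R_1}(u(t_1))\le P_{R_2}(u(t_2))+\frac{c_2}2G_{R_2}(u(t_2))+\frac C{c_1R_1}+\frac C{c_2R_2}.
\end{equation}
\end{lemma}
\begin{proof}
Put $\alpha=\int s^2\xi'(s)\rho$ and $\beta=\int s\xi'(s)j_r$, so that $\beta^2\le\alpha\gamma$. The functions $P_R(u(t))$ and $G_R(u(t))$ are $C^1$ in $(t,R)$, and
\begin{equation}\label{partials}
\partial_RP_R=-\frac\beta R,\qquad \partial_RG_R=-\frac\alpha R,\qquad \partial_tG_R=\frac{2\beta}R .
\end{equation}
Let $\mathcal F$ be the right hand side of \eqref{main}. By \eqref{virial} and Lemmas \ref{poh} and \ref{static}, $\partial_tP_R\ge2\gamma/R+\mathcal F$. Hence
\[
\dot P-\frac12\dot R\,\dot G\ge\frac1{2R}\big(4\gamma-4\dot R\beta+\dot R^2\alpha\big)+\mathcal F\ge\mathcal F .
\]
To prove \eqref{tent} take
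\[
R(t)=\min\{R_1+c_1(t-t_1),\ R_2+c_2(t_2-t)\},\qquad t_1\le t\le t_2 .
\]
On each linear piece, $P-\frac12\dot RG$ has derivative at least $-C/R^2$. At the corner it jumps upwards, because $G\ge0$. Finally $\int_{t_1}^{t_2}R^{-2}\dif t\le(c_1R_1)^{-1}+(c_2R_2)^{-1}$.
\end{proof}

We also need a weight which is close to $|x|^2/2$ on $B_R$. Define $\tilde f_R$ by
\begin{equation}\label{tilde}
\nabla\tilde f_R=\frac2\pi\int_0^R\nabla f_\sigma\dif\sigma=x\Big(1-\frac2\pi\arctan s\Big).
\end{equation}
A direct computation gives
\begin{equation}\label{tildeprop}
\max\{0,1-2s\}\,I\le D^2\tilde f_R\le I,\qquad
\Delta^2\tilde f_R=-\frac{16}{\pi R^2s(1+s^2)^3}\le0,\qquad
|\nabla\tilde f_R-x|\le\frac{r^2}R .
\end{equation}

\subsection{Propagation of energy}
The speed of an $H^1$ solution is not bounded. The next lemma shows that very little energy reaches the distance $R$ in times much smaller than $R^{1/2}$.

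\begin{lemma}[\textbf{Control on the tails}]\label{tails}
For every solution $u$ there are numbers $\varepsilon_R$, with $\varepsilon_R\to0$ as $R\to\infty$, such that for $R\ge\max\{1,2d\}$ and $t\ge0$,
\[
\int_{|x|>2R}|\nabla u(t)|^2\le\varepsilon_R+C\,t\,R^{-1/2}.
\]
\end{lemma}
\begin{proof}
Fix $b$ such that $H=-\Delta-V+b\ge1$. The norm $\|H^{1/2}\cdot\|_2$ is equivalent to the $H^1$ norm. Let
\[
\chi=\chi_0(\cdot/R),\qquad w=\chi u,\qquad A=(1+H/R)^{-1},\qquad z=Aw,\qquad\phi=\phi_u .
\]
Then $i\partial_tw=(H-b+\phi)w+F$, where $F=2\nabla\chi\cdot\nabla u+u\Delta\chi$ and $\|F\|_2\le C/R$. By the spectral theorem,
\begin{equation}\label{spectral}
\|z\|_{H^1}\le C,\qquad \|w-z\|_2=R^{-1}\|Hz\|_2\le CR^{-1/2}.
\end{equation}
We estimate the derivative of the truncated energy
\[
\E_R(t)=\langle w,HAw\rangle-b\|w\|_2^2+\frac12\int\phi|w|^2,
\]
where the scalar product is antilinear in the first argument.

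The operator $HA$ is bounded and commutes with $H$. Since $w=z+Hz/R$ and $\langle Hz,\phi Hz\rangle$ is real,
\[
\ddt\langle w,HAw\rangle=2\im\langle Hz,\phi w+F\rangle=-2\int\nabla\phi\cdot\im(\bar z\nabla z)+O(R^{-1/2}).
\]
We may replace $z$ by $w$ in the last integral. Indeed, after one integration by parts the difference is at most
\[
2\|w-z\|_2\Big(\|\nabla\phi\|_\infty\big(\|\nabla w\|_2+\|\nabla z\|_2\big)+\|\Delta\phi\|_3\|z\|_6\Big)\le CR^{-1/2}.
\]
As $\im(\bar w\nabla w)=\chi^2j$, we obtain
\[
\ddt\langle w,HAw\rangle=-2\int\chi^2\,\nabla\phi\cdot j+O(R^{-1/2}).
\]
Next, $|\chi^2(x)-\chi^2(x')|\le C|x-x'|/R$ implies $|\nabla\phi_w-\chi^2\nabla\phi|\le C\|\phi\|_\infty/R$. The continuity equation then gives
\[
\ddt\,\frac12\int\phi|w|^2=\int j\cdot\nabla(\chi^2\phi+\phi_w)=2\int\chi^2\,\nabla\phi\cdot j+O(R^{-1}),
\]
and also $\ddt\|w\|_2^2=O(R^{-1})$. Therefore $|\dot\E_R|\le CR^{-1/2}$.

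As $R\to\infty$ we have $\E_R(0)\to\E(u)$, because $w(0)\to u(0)$ in $H^1$ and $A\to1$ strongly. On the other hand $HA\le H$, and $V\le2Z/R$ outside $B_R$, so
\[
\E_R(t)\le\E(u)-\int(1-\chi^2)|\nabla u(t)|^2+\frac CR .
\]
The lemma follows with $\varepsilon_R=|\E(u)-\E_R(0)|+C/R$.
\end{proof}

\section{Properties of the limit solutions}\label{sec:limit}

\noindent In this section we assume only \ref{mol}. We fix a solution $u$ and an element $v\in\Omega(u)$, and denote by $U$ the solution with $U(0)=v$. By Lemma \ref{invariance}, $U$ has the same $H^1$ bound as $u$. For a functional $\Phi$ we write
\[
\langle\Phi\rangle_\tau=\frac1\tau\int_0^\tau\Phi(U(t))\dif t .
\]

\begin{proposition}[\textbf{Limit solutions do not radiate}]\label{norad}
For all $t\in\R$ and $R\ge1$,
\begin{equation}\label{noradeq}
|P_R(U(t))|\le C\Big(\frac{G_R(U(t))}R\Big)^{1/2}\le CR^{-1/2}.
\end{equation}
\end{proposition}
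\begin{proof}
Since $U(t)\in\Omega(u)$, it suffices to prove each of the two steps below for $t=0$.

\textbf{Step 1:} $|P_R(v)|\le CR^{-1/2}$. Let $u(t_n)\weakly v$ and $R,R'\ge1$. Passing to a subsequence, we may assume that $P_R(u(t_n))\to p$ and $P_{R'}(u(t_n))\to p'$. Apply \eqref{tent} to $u$, with radius $R$ at time $t_n$, radius $R'$ at time $t_m$, $c_1=R^{-1/2}$ and $c_2=R'^{-1/2}$. Letting $m\to\infty$ and then $n\to\infty$, we get $p\le p'+C(R^{-1/2}+R'^{-1/2})$. Exchanging $R$ and $R'$,
\[
|p-p'|\le C(R^{-1/2}+R'^{-1/2}).
\]
The function $\xi(r/R)-\xi(r/R')$ vanishes at infinity, so by Rellich's theorem $P_R-P_{R'}$ is weakly sequentially continuous on $H^1$. Hence $p-p'=P_R(v)-P_{R'}(v)$. We conclude by letting $R'\to\infty$, as $P_{R'}(v)\to0$ by dominated convergence.

\textbf{Step 2: Conclusion.} Let $c>0$. Apply \eqref{tent} to $U$ with $t_1=0$, $R_1=R$, $c_1=c$, $c_2=R_2^{-1/2}$ and $t_2$ large enough. By Step 1, the terms involving $R_2$ are $O(R_2^{-1/2})$. Letting $R_2\to\infty$,
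\[
P_R(v)\le\frac c2G_R(v)+\frac C{cR}.
\]
Taking instead $t_2=0$, $R_2=R$, $c_2=c$, $c_1=R_1^{-1/2}$ and $R_1\to\infty$, we obtain the same bound for $-P_R(v)$. Optimising in $c$ gives \eqref{noradeq}.
\end{proof}

We do not know that $U$ stays localised, or that it has finite variance. It nevertheless satisfies one half of the virial theorem. Set
\[
\mathcal Q=2T+\frac12D+\int\rho\;x\cdot\nabla V .
\]

\begin{proposition}[\textbf{Virial theorem for limit solutions}]\label{virthm}
We have $\limsup_{\tau\to\infty}\langle\mathcal Q\rangle_\tau\le0$.
\end{proposition}
\begin{proof}
Fix $L\ge4$, and put $R=L\tau^2$ and $R'=LR$. Below, $o(1)$ refers to $\tau\to\infty$ with $L$ fixed, uniformly for $t\in[0,\tau]$. By \eqref{partials},
\begin{equation}\label{Ggrowth}
G_\sigma(U(t))\le G_\sigma(v)+C\tau/\sigma\qquad\text{for all }\sigma>0,
\end{equation}
and $G_\sigma(v)\to0$ as $\sigma\to\infty$. This and Lemma \ref{tails} give
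\begin{equation}\label{ext}
\int_{|x|>2R}|U(t)|^2=o(1),\qquad\int_{|x|>2R}|\nabla U(t)|^2\le CL^{-1/2}+o(1).
\end{equation}
We use \eqref{virial} for $U$ with $f=\tilde f_{R'}$. By \eqref{tildeprop}, $f$ is convex, $\Delta^2f\le0$, and $D^2f\ge(1-4/L)I$ on $B_{2R}$. Together with \eqref{ext}, this yields
\begin{gather*}
\mathcal K_f\ge2T-CL^{-1/2}-o(1),\\
\mathcal C_f\ge\frac12\Big(1-\frac4L\Big)\Big(D-2\|\phi_U\|_\infty\int_{|x|>2R}|U|^2\Big)\ge\frac D2-\frac CL-o(1).
\end{gather*}
Moreover $\int\rho\,|\nabla f-x|\,|\nabla V|\le C/R'$ by \eqref{tildeprop} and \eqref{hardy}. Hence
\begin{equation}\label{almost}
\ddt\int\nabla f\cdot j\ge\mathcal Q(U(t))-CL^{-1/2}-o(1).
\end{equation}
Finally, \eqref{tilde}, \eqref{noradeq} and \eqref{Ggrowth} give
\[
\Big|\int\nabla f\cdot j\Big|\le\int_0^{R'}|P_\sigma(U(t))|\dif\sigma
\le C+C\int_1^{R'}\Big(\frac{G_\sigma(v)}\sigma\Big)^{1/2}\dif\sigma+C\tau^{1/2}\log R'.
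\]
The right hand side is $o(\tau)$, since $R'^{1/2}=L\tau$ and $G_\sigma(v)\to0$. Averaging \eqref{almost} over $[0,\tau]$, we find $\limsup\langle\mathcal Q\rangle_\tau\le CL^{-1/2}$, and $L$ is arbitrary.
\end{proof}

\begin{proposition}[\textbf{Bound on the charge}]\label{charge}
Let $T_*=\sup_{t\in\R}T(U(t))$. Then
\[
M(v)\le2Z+4d\,(2ZT_*)^{1/2}.
\]
\end{proposition}
\begin{proof}
Write $M=M(v)$. We claim that
\begin{equation}\label{claim}
\frac{M^2}2\le Z\big(M^{1/2}+2d\,T_*^{1/2}\big)^2 .
\end{equation}
Suppose not, so that in particular $M>0$. For each $t$, the function $R\mapsto G_R(U(t))$ decreases from $\pi M/2$ to $0$, and its derivative is negative by \eqref{partials}. For $0<\kappa<\pi M/2$, the equation
\[
G_{R(t)}(U(t))=\kappa
\]
therefore defines a $C^1$ function $R(t)$ on $\R$.

By \eqref{hardy} there is $\delta>0$ such that $U(t)$ has charge at least $M/2$ outside $B_\delta$, for all $t$. Thus $\kappa\ge\frac M2g(\delta/R(t))$, and so $\inf_tR(t)\to\infty$ as $\kappa\to0$. Also, for every $\varepsilon>0$,
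\[
0\le M-M_{R(t)}(U(t))=\int\xi(s)|U(t)|^2\le\varepsilon^2M+\frac\kappa{g(\varepsilon)},
\]
so $M_{R(t)}(U(t))\to M$ as $\kappa\to0$, uniformly in $t$.

We can then fix $\kappa$ so small that $R(t)\ge1$ and the bracket in \eqref{main} is at least some $c_0>0$ for all $t$. Since $\dot G=0$, the function $P(t)=P_{R(t)}(U(t))$ satisfies
\[
\dot P(t)\ge\frac{c_0}{R(t)^2},\qquad t\in\R .
\]
As $P$ is bounded, $\int_\R R(t)^{-2}\dif t<\infty$. Hence there are sequences $t_n^\pm\to\pm\infty$ with $R(t_n^\pm)\to\infty$, and Proposition \ref{norad} gives $P(t_n^\pm)\to0$. This is impossible for a strictly increasing function, and \eqref{claim} is proved.

Taking square roots in \eqref{claim},
\[
M\le(2ZM)^{1/2}+2d(2ZT_*)^{1/2}\le Z+\frac M2+2d(2ZT_*)^{1/2},
\]
which is the assertion.
\end{proof}

\section{The case of an atom}\label{sec:atom}

\subsection{Proof of Theorem \ref{thmA}}
\begin{proof}[Proof of Theorem \ref{thmA}]
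Let $v\in\Omega(u)$ and let $U$ be as in Section \ref{sec:limit}. Since $d=0$, Proposition \ref{charge} gives $M(v)\le2Z$. The first estimate in \eqref{local} follows by weak compactness and Rellich's theorem.

Under \ref{atom} we have $x\cdot\nabla V=-V$, so $\mathcal Q=T+\E$. By Proposition \ref{virthm} and the conservation of energy, $\E(v)\le0$. Lemma \ref{CS} with $\mu=2Z$ now gives, for the function $v$,
\[
T+\frac D2\le Z\phi_v(0)\le Z^{3/2}D^{1/2}+\frac T2\le\frac{Z^3}2+\frac D2+\frac T2 .
\]
Hence $T(v)\le Z^3$.

It remains to prove the second estimate in \eqref{local}. Take $t_n\to+\infty$ realising the upper limit and such that $u(t_n)\weakly v$. Let $u_n=u(t_n+\cdot)$ and $z_n=u_n-U$. Since $U(t)\in\Omega(u)$, we have $T(U(t))\le Z^3$ for all $t$. It is therefore enough to show that $\nabla z_n\to0$ in $L^2((0,\tau)\times B_r)$.

Along a subsequence, the measures $\nu_n=\big(\int_0^\tau|\nabla z_n|^2\dif t\big)\dif x$ converge vaguely to a finite measure $\nu$. Let $f$ be the radial weight with $\nabla f=x\chi_0(x/R)$, and integrate \eqref{virial} over $[0,\tau]$, both for $u_n$ and for $U$. Here $\nabla f$ has compact support and $\nabla f\cdot\nabla V=-\chi_0(x/R)V$. For each $t$, $|u_n|^2\to|U|^2$ in $L^2_{\rm loc}$ and $\nabla\phi_{u_n}\weakly\nabla\phi_U$ in $L^2$. Thus all the terms other than the one containing $D^2f$ converge to the corresponding terms for $U$. That term then converges too, and by weak convergence
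\[
\int_0^\tau\!\!\int D^2f(\nabla\bar z_n,\nabla z_n)\to0 .
\]
Now $D^2f=I$ on $B_R$, $D^2f=0$ outside $B_{2R}$, and $|D^2f|\le C$ uniformly in $R$. Hence
\[
\nu(B_R)\le C\,\nu(\{R\le|x|\le2R\}).
\]
Letting $R\to\infty$ gives $\nu=0$, as required.
\end{proof}

\section{The case of a molecule}\label{sec:mol}

\noindent Under \ref{mol} we have
\begin{equation}\label{forces}
\int\rho\;x\cdot\nabla V=-\int V\rho-\sum_{k=1}^KZ_k\,a_k\cdot F_k,\qquad F_k(u)=\int\rho\,\frac{x-a_k}{|x-a_k|^3}.
\end{equation}
Hardy's inequality only gives $|F_k|\le4T$, which cannot be absorbed when $Zd$ is large. We exploit the cancellation in $F_k$. Let $\nabla_k^\perp$ be the part of the gradient orthogonal to $x-a_k$, and set
\[
A_k(u)=\int\frac{|\nabla_k^\perp u|^2}{|x-a_k|}\in[0,+\infty].
\]

\begin{lemma}[\textbf{Force on a nucleus}]\label{force}
For every $u\in H^1$ we have $|F_k(u)|^2\le\phi_u(a_k)A_k(u)$. For every solution $u$ and every $\tau>0$,
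\[
\int_0^\tau A_k(u(t))\dif t\le2Z\int_0^\tau T(u(t))\dif t+C .
\]
\end{lemma}
\begin{proof}
On the unit sphere, $\int_{\mathbb S^2}\nabla_\omega h\dif\omega=2\int_{\mathbb S^2}h\,\omega\dif\omega$. Using polar coordinates around $a_k$, we obtain
\[
F_k=\frac12\int\frac{\nabla_k^\perp\rho}{|x-a_k|},
\]
and the first estimate follows by the Cauchy-Schwarz inequality.

For the second we use the Morawetz weight $f=(\varepsilon^2+|x-a_k|^2)^{1/2}$; see \cite{LS}. It is convex and satisfies
\[
|\nabla f|\le1,\qquad\Delta^2f\le0,\qquad D^2f(\nabla\bar u,\nabla u)\ge|\nabla_k^\perp u|^2/f .
\]
By \eqref{virial} and \eqref{hardy},
\[
\ddt\int\nabla f\cdot j\ge2\int\frac{|\nabla^\perp_ku|^2}f-4ZT .
\]
Integrate in time and let $\varepsilon\to0$, using monotone convergence.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
\begin{proof}[Proof of Theorem \ref{thmB}]
In this proof $C$ denotes absolute constants. Let $v$ and $U$ be as in Section \ref{sec:limit}. Put $B=T+D$ and $B_\infty=\limsup_{\tau\to\infty}\langle B\rangle_\tau$, which is finite. By Lemma \ref{CS} and Jensen's inequality, $\langle\|\phi_U\|_\infty\rangle_\tau\le2\langle B\rangle_\tau^{2/3}$. Lemma \ref{force} and the Cauchy-Schwarz inequality in time then give
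\[
\limsup_{\tau\to\infty}\langle|F_k|\rangle_\tau\le\big(2B_\infty^{2/3}\big)^{1/2}(2ZB_\infty)^{1/2}=2Z^{1/2}B_\infty^{5/6}.
\]
Inserting these estimates and \eqref{forces} in Proposition \ref{virthm}, we find
\[
\frac12B_\infty\le2ZB_\infty^{2/3}+2Z^{3/2}d\,B_\infty^{5/6}.
\]
Both exponents on the right are smaller than $1$, and the charge does not appear. Writing $B_\infty=Z^3\theta^6$ with $\theta\ge0$, we get $\theta^2\le4+4Zd\,\theta$. Hence $B_\infty\le Z^3(2+4Zd)^6$.

Since $\E$ is conserved and $\E\le B$, we have $\E(v)\le B_\infty$. By Lemma \ref{CS} and Young's inequality, at every time
\[
\frac12B(U(t))\le\E(v)+2ZB(U(t))^{2/3}\le B_\infty+\frac14B(U(t))+CZ^3 .
\]
Thus $B(U(t))\le CZ^3(1+Zd)^6$ for all $t$. This proves the bound on $T(v)+D(v)$, and it also bounds $T_*$. The estimate on $M(v)$ follows from Proposition \ref{charge}, and the last statement from Rellich's theorem.
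\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose that $\Psi\in H^2(\R^{3N})$ is a normalised eigenfunction of $H_N$. Let $\rho$ be the sum of the $N$ one-particle marginals of $|\Psi|^2$, so that $\int\rho=N$. Define $F_k$ by \eqref{forces}. Define $T$, $A_k$ and $\mathcal K_f$ by applying the one-body expressions in the variable $x_i$, integrating over the other variables, and summing over $i$. By the Cauchy-Schwarz inequality, the one-body estimates \eqref{hardy} and Lemma \ref{static} remain valid with $M_R\le M=N$, and so does the first part of Lemma \ref{force}.

For a weight $f$, the virial identity for $\sum_if(x_i)$ and the stationary state $\Psi$ reads
\begin{equation}\label{manyvirial}
0=\mathcal K_f+\int\rho\,\nabla f\cdot\nabla V+\sum_{i<j}\int_{\R^{3N}}\frac{(\nabla f(x_i)-\nabla f(x_j))\cdot(x_i-x_j)}{|x_i-x_j|^3}|\Psi|^2 .
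\end{equation}
We make three convex choices of $f$, for which the last integrand is nonnegative.

The Morawetz weight gives $A_k\le2ZT$, as in Lemma \ref{force}. Therefore $|F_k|\le(NT)^{1/4}(2ZT)^{1/2}$.

The weight $\tilde f_R$, with $R\to\infty$, gives $2T+\int\rho\,x\cdot\nabla V\le0$ by \eqref{tildeprop}. By \eqref{forces},
\[
2T\le Z(NT)^{1/2}+Zd\,(NT)^{1/4}(2ZT)^{1/2}.
\]
Writing $T=NZ^2\theta^4$ with $\theta>0$, we get $2\theta^2\le1+\sqrt2\,Zd\,\theta$, so that $\theta\le(1+Zd)/\sqrt2$. Hence
\begin{equation}\label{Tbound}
N^{1/2}+2d\,T^{1/2}\le N^{1/2}\big(1+Zd(1+Zd)^2\big)\le N^{1/2}(1+Zd)^3 .
\end{equation}

Finally take $f=f_R$, multiply \eqref{manyvirial} by $R^2$, and let $R\to\infty$. We have $R^2\nabla f_R\to|x|x$. As in \cite{LL}, we use
\[
(|x|x-|x'|x')\cdot(x-x')=\frac{|x|+|x'|}2\Big(|x-x'|^2+(|x|-|x'|)^2\Big)\ge\frac12|x-x'|^3 .
\]
Fatou's lemma, Lemma \ref{static} and \eqref{Tbound} yield
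\[
\frac{N(N-1)}4\le Z\big(N^{1/2}+2d\,T^{1/2}\big)^2\le ZN(1+Zd)^6 .
\]
Thus $N\le4Z(1+Zd)^6+1$, contrary to the assumption.
\end{proof}

\section*{Appendix A: Proof of the Pohozaev-type inequality}

\begin{proof}[Proof of Lemma \ref{poh}]
The field $\mathbf E=-\nabla\phi_u$ belongs to $L^2\cap H^1_{\rm loc}$. It is curl free, and $\diver\mathbf E=4\pi\rho$. Hence
\[
4\pi\rho\,\mathbf E=\diver\Big(\mathbf E\otimes\mathbf E-\frac12|\mathbf E|^2I\Big).
\]
Multiply by $\chi_0(x/L)\nabla f_R$ and integrate by parts. The term containing $\nabla\chi_0$ is $O(L^{-1}\|\mathbf E\|_2^2)$, so letting $L\to\infty$ we obtain
\[
4\pi\,\mathcal C_{f_R}=\int\Big(\frac12\Delta f_R\,|\mathbf E|^2-D^2f_R(\mathbf E,\mathbf E)\Big).
\]
Write $\nabla f_R=y(r)x/r$, where $y=r^2\eta(r)$ and $\eta(r)=(R^2+r^2)^{-1}$. Split $\mathbf E$ into its radial component $E_r$ and its tangential part $\mathbf E^\perp$. The integrand equals
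\[
\Big(\frac yr-\frac{y'}2\Big)E_r^2+\frac{y'}2|\mathbf E^\perp|^2=-\frac{r^2\eta'}2E_r^2+\frac{y'}2|\mathbf E^\perp|^2 .
\]
Since $\eta'\le0$ and $y'\ge0$, both terms are nonnegative, and we drop the second.

Let $m(r)=\int_{B_r}\rho$. By Gauss' law, $\int_{\partial B_r}E_r\dif\sigma=4\pi m(r)$, and therefore $\int_{\partial B_r}E_r^2\dif\sigma\ge4\pi m(r)^2/r^2$. It follows that
\[
\mathcal C_{f_R}\ge\frac12\int_0^\infty|\eta'|\,m^2\dif r\ge\frac12\,\frac{\big(\int_0^\infty|\eta'|\,m\dif r\big)^2}{\int_0^\infty|\eta'|\dif r}.
\]
We conclude by noting that $\int_0^\infty|\eta'|\dif r=R^{-2}$ and $\int_0^\infty|\eta'|\,m\dif r=\int\eta\rho=R^{-2}M_R$.
\end{proof}

\end{document}
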